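\documentclass[11pt]{amsart}

\usepackage{amssymb, mathtools}
\usepackage[vmargin=1in, hmargin=1.25in]{geometry}
\usepackage[shortlabels]{enumitem}
\usepackage[colorlinks=true, linkcolor=blue, citecolor=blue, urlcolor=blue]{hyperref}

\setenumerate[0]{label=(\alph*)}
\numberwithin{equation}{section}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{maintheorem}{Theorem}
\renewcommand{\themaintheorem}{\Alph{maintheorem}}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{stepsa}{Step}
\newtheorem{stepsb}{Step}
\newtheorem{stepsc}{Step}
\newtheorem{stepsd}{Step}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{example}[theorem]{Example}

\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\EL}{EL}
\DeclareMathOperator{\SL}{SL}
\DeclareMathOperator{\St}{St}
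\DeclareMathOperator{\SR}{SR}
\DeclareMathOperator{\HH}{H}
\DeclareMathOperator{\CC}{C}
\DeclareMathOperator{\KK}{K}
\DeclareMathOperator{\VIC}{VIC}
\DeclareMathOperator{\Rel}{Rel}
\DeclareMathOperator{\diag}{diag}
\DeclareMathOperator{\tr}{tr}
\newcommand\Z{\mathbb{Z}}
\newcommand\Q{\mathbb{Q}}
\newcommand\R{\mathbb{R}}
\newcommand\Cx{\mathbb{C}}
\newcommand\Field{\mathbb{F}}
\newcommand\cD{\mathcal{D}}
\newcommand\cF{\mathcal{F}}
\newcommand\cK{\mathcal{K}}
\newcommand\fS{\mathfrak{S}}
\newcommand\ft{\mathfrak{t}}
\newcommand\fsl{\mathfrak{sl}}
\newcommand\fgl{\mathfrak{gl}}
\newcommand\tY{\widetilde{Y}}
\newcommand\oG{\overline{G}}
\newcommand{\arxiv}[1]{\href{http://arxiv.org/abs/#1}{{\tt arXiv:#1}}}

\title[Volodin spaces and congruence subgroups]{Twisted homological stability of slope one via Volodin spaces, with applications to congruence subgroups}
\author{Claude}
\date{Autonomous unpublished manuscript}

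\begin{document}

\begin{abstract}
Let $R$ be a ring satisfying Bass's stable rank condition $(\SR_r)$ with $r \geq 3$. Putman proved that $\GL_n(R)$ and its finite-index congruence subgroups have the same $k^{\text{th}}$ homology, with finite-dimensional polynomial coefficients of degree $d$ in characteristic $0$, once $n \geq 2k+2d+2r-1$. We improve this to $n \geq \max(r,k+d+1,k+r-1)$, and allow all finite-index subgroups and infinite-dimensional coefficients. For the elementary group we obtain the range $n \geq \max(3,k+r-1)$, which is independent of the coefficients and is optimal for $r=3$. We also prove homological stability of slope one, with polynomial coefficients in characteristic $0$, for general linear groups over every ring of finite stable rank.
\end{abstract}

\maketitle

\section{Introduction}
\label{section:introduction}

Let $V$ be an algebraic representation of $\SL_n$ in characteristic $0$. Borel \cite{Borel1, Borel2} showed that in low degrees, $\HH_k(\Gamma;V)$ is the same for all finite-index subgroups $\Gamma$ of $\SL_n(\Z)$. By work of Li--Sun \cite{LiSun}, this holds for $n \geq k+2$, whatever $V$ is. These proofs are analytic and apply only to arithmetic groups. For general rings of finite stable rank, there are analogues due to Charney \cite{Charney} for constant coefficients and to Putman \cite{Putman} for twisted ones. Their ranges grow like $2k$, and Putman's also grows with the coefficients. In this paper we prove, for all such rings, a theorem with the same shape as the analytic one.

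\subsection{Stable rank and VIC-modules}

We follow the conventions of \cite{Putman}. Rings are unital and need not be commutative. A ring $R$ satisfies $(\SR_r)$ if for each $n \geq r$ and each unimodular $(c_1,\ldots,c_n) \in R^n$, some vector of the form $(c_1+b_1c_n,\ldots,c_{n-1}+b_{n-1}c_n)$ is unimodular. Equivalently, its stable rank is at most $r-1$. Semilocal rings satisfy $(\SR_2)$, and module-finite algebras over commutative Noetherian rings of dimension $s$ satisfy $(\SR_{s+2})$; see \cite{Bass}. Our main theorems are stated for $r \geq 3$. This excludes no rings, since $(\SR_2)$ implies $(\SR_3)$.

The category $\VIC(R)$ has as objects the finite-rank free right $R$-modules. Its morphisms are injections together with a chosen complement to the image. A {\em $\VIC(R)$-module} over a commutative ring $\Bbbk$ is a functor $M$ from $\VIC(R)$ to $\Bbbk$-modules. We abbreviate the $\GL_n(R)$-module $M(R^n)$ to $M_n$. The {\em shift} of $M$ is $\Sigma M = M(- \oplus R)$, and $DM$ is the cokernel of the natural map $M \rightarrow \Sigma M$.

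\begin{definition}
A $\VIC(R)$-module $M$ is {\em polynomial of degree $-1$ starting at $m$} if it vanishes in ranks at least $m$. For $d \geq 0$, it is {\em polynomial of degree $d$ starting at $m$} if
\begin{itemize}
\item morphisms whose source has rank at least $m$ induce injections, and
\item $DM$ is polynomial of degree $d-1$ starting at $m-1$.
\end{itemize}
\end{definition}

\subsection{Elementary groups}

Write $e_{ij}(a)$ for the elementary matrices and $\EL_n(R)$ for the group they generate. Our first theorem is about one representation of one group, and involves no $\VIC(R)$-module.

\begin{definition}
A representation $V$ of $\EL_n(R)$ is {\em root-unipotent} if for each elementary matrix $e$, every vector of $V$ is killed by some power of $e-1$.
\end{definition}

\begin{example}
Algebraic representations of $\SL_n$ are root-unipotent representations of $\SL_n(\Z)$. For any $R$, if $M$ is a polynomial $\VIC(R)$-module starting at $m$, then $M_n$ is root-unipotent for $n \geq m$; see Lemma \ref{lemma:unipotent}.
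\end{example}

\begin{maintheorem}
\label{maintheorem:el}
Let $R$ be a ring satisfying $(\SR_r)$ with $r \geq 3$, and let $n \geq 3$. Let $V$ be a root-unipotent representation of $\EL_n(R)$, of any dimension, over a field of characteristic $0$. For every finite-index subgroup $\Gamma$ of $\EL_n(R)$, the map
\[\HH_k(\Gamma;V) \rightarrow \HH_k(\EL_n(R);V)\]
is an isomorphism for $n \geq k+r-1$.
\end{maintheorem}

For $R = \Z$ this is the range $n \geq k+2$ of Li--Sun, now obtained without automorphic forms. The same range holds for all Dedekind domains and for integral group rings of finite groups. For $\Z[x_1,\ldots,x_s]$ we get $n \geq k+s+2$. Other results of this strength for arithmetic groups are due to Harder \cite{Harder} over function fields and to Bader--Sauer \cite{BaderSauer} with unitary coefficients. For general $R$, the closest result is in \cite{Putman}. It treats elementary congruence subgroups and finite-dimensional $V = M_n$, in the range $n \geq 2k+\max(2d+r-1,m,r)+1$.

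\subsection{General linear groups}

For a subgroup $\cK \subset \KK_1(R)$, let $\GL_n^{\cK}(R)$ be its preimage in $\GL_n(R)$. Examples include $\GL_n(R)$ itself, and $\SL_n(R)$ when $R$ is commutative.

\begin{maintheorem}
\label{maintheorem:gl}
Let $R$ be a ring satisfying $(\SR_r)$ with $r \geq 3$, and let $\cK \subset \KK_1(R)$ be a subgroup. Let $M$ be a $\VIC(R)$-module over a field of characteristic $0$ that is polynomial of degree $d \geq 0$ starting at $m \geq 0$. Then
\[\HH_k(\GL_n^{\cK}(R);M_n) \rightarrow \HH_k(\GL_{n+1}^{\cK}(R);M_{n+1})\]
is an isomorphism for $n \geq \max(m,r,k+d+1,k+r-1)$ and a surjection for $n \geq \max(m,r,k+d,k+r-2)$.
\end{maintheorem}

The earlier theorems that apply to all rings of finite stable rank \cite{VanDerKallen, Suslin, RandalWilliamsWahl, Putman} hold integrally, but they need $n$ to be at least $2k$. Ranges of slope one were known for special rings. With constant coefficients, these include the following:
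\begin{itemize}
\item rings with many units, integrally (Nesterenko--Suslin \cite{NesterenkoSuslin}, Schlichting \cite{Schlichting});
\item number rings, rationally (Li--Sun \cite{LiSun});
\item rings of stable rank one, Euclidean domains, and certain Dedekind domains, after inverting $2$ (Bernard--Miller--Sroka \cite{BernardMillerSroka}, extending Kupers--Miller--Patzt \cite{KupersMillerPatzt}).
\end{itemize}
Where \cite{BernardMillerSroka} applies, its range is one better than ours. For general $R$, Theorem \ref{maintheorem:gl} appears to be new even for constant rational coefficients.

\subsection{Congruence subgroups}

Combining the two theorems gives our main result.

\begin{maintheorem}
\label{maintheorem:congruence}
Let $R$, $r$, $\cK$, and $M$ be as in Theorem \ref{maintheorem:gl}. For every finite-index subgroup $\Gamma$ of $\GL_n^{\cK}(R)$, the map
\[\HH_k(\Gamma;M_n) \rightarrow \HH_k(\GL_n^{\cK}(R);M_n)\]
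is an isomorphism for $n \geq \max(m,r,k+d+1,k+r-1)$.
\end{maintheorem}

Putman \cite[Theorem C]{Putman} proved this for $n \geq \max(m,2k+2d+2r-1)$, assuming that each $M_n$ is finite-dimensional and that $\Gamma$ is the congruence subgroup of a finite-index ideal. Our range contains his in all cases, including rings satisfying $(\SR_2)$, for which we take $r=3$.

\begin{remark}
For $r=3$ and constant coefficients, Theorems \ref{maintheorem:el} and \ref{maintheorem:congruence} cover the degrees $k \leq n-2$. For every $n \geq 3$, both can fail in degree $n-1$; see Proposition \ref{proposition:sharp}.
\end{remark}

\begin{remark}
Unlike in Theorem \ref{maintheorem:el}, the range in Theorem \ref{maintheorem:congruence} has to depend on $d$. For instance, $\wedge^d \Q^d$ has nonzero coinvariants under $\SL_d(\Z)$, but not under $\GL_d(\Z)$. We do not claim that the term $k+d+1$ is optimal when $k>0$.
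\end{remark}

\subsection{The approach}

Our main tool is the Volodin space $X_n(R)$, the union of the classifying spaces of the triangular subgroups of $\EL_n(R)$. Two facts about it come from earlier work. First, a theorem of Suslin \cite{Suslin} lets one pass between $X_n(R)$ and $\EL_n(R)$ in a range of slope one. Second, the rational homology of $X_n(R)$ can be computed with nilpotent Lie algebras. This idea was used by Goodwillie \cite{Goodwillie} and Suslin--Wodzicki \cite{SuslinWodzicki}.

What we add is a change of rings between two applications of Suslin's theorem. The Lie algebra model sees $R \otimes \Q$ and a finite quotient $F$ of $R$ as unrelated to each other. It also has a filtration that replaces $R \otimes \Q$ by a commutative local ring $B$. We can therefore trade $R$ for $B \times F$. Over that ring the relevant group is a direct product with a finite factor, so Theorem \ref{maintheorem:el} comes down to the K\"{u}nneth formula. In the same way, Theorem \ref{maintheorem:gl} comes down to the representation theory of $\SL_n(\Q)$.

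\subsection{Outline}
Background on Volodin spaces and their Lie algebra models is in \S \ref{section:volodin} and \S \ref{section:lie}. We change rings in \S \ref{section:degeneration} and prove Theorem \ref{maintheorem:el} in \S \ref{section:el}. Theorem \ref{maintheorem:gl} needs a vanishing theorem for $\SL_n(\Q)$, proved in \S \ref{section:vanishing}, and some facts about $\VIC(R)$-modules, proved in \S \ref{section:unipotence}. Its proof is in \S \ref{section:gl}. Theorem \ref{maintheorem:congruence} and the sharpness of our range are in \S \ref{section:congruence}.

\subsection{Conventions}
Since there are no finiteness hypotheses, we may restrict scalars to $\Q$. Unless stated otherwise, all modules, chains, and homology groups are over $\Q$. An {\em algebraic} representation is a direct sum of finite-dimensional algebraic ones.

A chain map is {\em $c$-connected} if its cone has no homology in degrees at most $c$. This means that it is an isomorphism on $\HH_k$ for $k<c$ and a surjection on $\HH_c$. We use the spectral sequence comparison theorem in the following form. If a map of first quadrant spectral sequences is an isomorphism on $E^2_{pq}$ for $p+q<c$ and a surjection for $p+q=c$, then the underlying chain map is $c$-connected.

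\section{Background I: Volodin spaces}
\label{section:volodin}

Throughout this section, $R$ is a ring and $n \geq 3$. A reference is \cite{Suslin}.

\subsection{Basic definitions}

Regard a strict partial order $\sigma$ on $\{1,\ldots,n\}$ as a set of pairs $(i,j)$. Let $\ft^{\sigma}(R)$ be the set of matrices supported on $\sigma$, and let $T^{\sigma}(R) = 1+\ft^{\sigma}(R)$. The {\em Volodin space} is the simplicial set
\[X_n(R) = \bigcup_{\sigma} BT^{\sigma}(R) \subset B\EL_n(R).\]
The Steinberg group $\St_n(R)$ has generators $x_{ij}(a)$ for $i \neq j$ and $a \in R$, and relations
\begin{align*}
x_{ij}(a)x_{ij}(b) &= x_{ij}(a+b),\\
[x_{ij}(a),x_{jl}(b)] &= x_{il}(ab) && (i \neq l),\\
[x_{ij}(a),x_{kl}(b)] &= 1 && (j \neq k,\ i \neq l).
\end{align*}
The generators and relations supported on $\sigma$ present $T^{\sigma}(R)$, and each relation is supported on some $\sigma$. So the $T^{\sigma}(R)$ are subgroups of $\St_n(R)$, and $\pi_1(X_n(R)) = \St_n(R)$. We view $\St_n(R)$-modules as local systems on $X_n(R)$.

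Let $Y_n(R)$ and $\tY_n(R)$ be the connected covers of $X_n(R)$ with deck groups $\EL_n(R)$ and $\St_n(R)$. In both cases, a $p$-simplex is a tuple $(g_0,\ldots,g_p)$ of elements of the deck group such that all the $g_i^{-1}g_j$ lie in a single $T^{\sigma}(R)$. The deck group acts by left translation.

\subsection{Suslin's theorem}

For $i \geq 2$, Volodin's unstable K-groups are $\KK_{i,n}(R) = \pi_{i-1}(Y_n(R))$.

\begin{theorem}[{Suslin \cite{Suslin}}]
\label{theorem:suslin}
If $R$ has stable rank $s$, then $\KK_{i,n}(R) \rightarrow \KK_{i,n+1}(R)$ is surjective for $n \geq s+i-1$ and bijective for $n \geq s+i$.
\end{theorem}

Hence if $R$ satisfies $(\SR_r)$, then the maps $Y_n(R) \rightarrow Y_{n+1}(R)$ and $\tY_n(R) \rightarrow \tY_{n+1}(R)$ are $(n-r+1)$-connected. For the rest of this section we assume $(\SR_r)$, and we allow $r=2$. The next lemma is also essentially Suslin's.

\begin{lemma}
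\label{lemma:trivialaction}
The deck groups act trivially on $\HH_q(Y_n(R))$ and $\HH_q(\tY_n(R))$ for $q \leq n-r$.
\end{lemma}
\begin{proof}
Let $Z_n$ be either cover, $G_n$ its deck group, and $\iota\colon Z_n \rightarrow Z_{n+1}$ the stabilization map. Since $\iota_{\ast}$ is equivariant and is injective in these degrees, it suffices to show that $G_{n+1}$ fixes its image.

Let $U^+$ and $U^-$ be the subgroups of $G_{n+1}$ generated by the elementary generators in the last column and the last row. They generate $G_{n+1}$, and the image of $G_n$ normalizes them. Take $u \in U^{\pm}$ and a simplex $(g_0,\ldots,g_p)$ of $Z_n$ belonging to an order $\sigma$. Let $\sigma^{\pm}$ be $\sigma$ with $n+1$ added as a largest, respectively smallest, element. In $G_{n+1}$ we have
\[g_a^{-1} u g_b = (g_a^{-1} u g_a)(g_a^{-1} g_b) \in T^{\sigma^{\pm}}(R).\]
Thus the tuples $(g_0,\ldots,g_i,ug_i,\ldots,ug_p)$ are simplices of $Z_{n+1}$. They give a homotopy from $\iota$ to $u \cdot \iota$.
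\end{proof}

\subsection{Comparison with group homology}

We need to transfer both vanishing statements and stability statements.

\begin{lemma}
\label{lemma:absolute}
Let $G$ be $\EL_n(R)$ or $\St_n(R)$, and let $N$ be a $G$-module.
\begin{enumerate}
\item If $c \leq n-r$ and $\HH_k(G;N)=0$ for $k \leq c$, then $\HH_k(X_n(R);N)=0$ for $k \leq c$.
\item If $c \leq n-r+1$ and $\HH_k(X_n(R);N)=0$ for $k \leq c$, then $\HH_k(G;N)=0$ for $k \leq c$.
\end{enumerate}
\end{lemma}
\begin{proof}
Let $Z$ be the cover with deck group $G$. There is a spectral sequence
\begin{equation}
\label{eqn:coverss}
E^2_{pq} = \HH_p(G;\HH_q(Z) \otimes N) \Longrightarrow \HH_{p+q}(X_n(R);N).
\end{equation}
We have $E^2_{p0} = \HH_p(G;N)$, and Lemma \ref{lemma:trivialaction} gives $E^2_{pq} = E^2_{p0} \otimes \HH_q(Z)$ for $q \leq n-r$. This implies (a). For (b), suppose that $p \leq c$ is minimal with $E^2_{p0} \neq 0$. The differentials leaving this term land in columns to the left of $p$ and in rows $q \leq p-1 \leq n-r$. Those terms vanish, so $E^{\infty}_{p0} \neq 0$, a contradiction.
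\end{proof}

\begin{lemma}
\label{lemma:relative}
Let $N \rightarrow N'$ be an equivariant map from an $\EL_n(R)$-module to an $\EL_{n+1}(R)$-module. Consider
\begin{align*}
\phi&\colon \CC_{\bullet}(\EL_n(R);N) \rightarrow \CC_{\bullet}(\EL_{n+1}(R);N'),\\
\psi&\colon \CC_{\bullet}(X_n(R);N) \rightarrow \CC_{\bullet}(X_{n+1}(R);N').
\end{align*}
\begin{enumerate}
\item If $c \leq n-r+1$ and $\phi$ is $c$-connected, then so is $\psi$.
\item If $c \leq n-r+2$ and $\psi$ is $c$-connected, then so is $\phi$.
\end{enumerate}
\end{lemma}
\begin{proof}
Dropping $R$ from the notation, factor $\psi$ as
\[(\CC_{\bullet}(Y_n) \otimes N)_{\EL_n} \xrightarrow{f} (\CC_{\bullet}(Y_{n+1}) \otimes N)_{\EL_n} \xrightarrow{g} (\CC_{\bullet}(Y_{n+1}) \otimes N')_{\EL_{n+1}}.\]
The actions on $Y_n$ and $Y_{n+1}$ are free, so $f$ is $(n-r+1)$-connected by Theorem \ref{theorem:suslin}. Let $\Rel_p$ be the $p^{\text{th}}$ homology of the cone of $\phi$. The relative form of \eqref{eqn:coverss} converges to the homology of the cone of $g$. It has $E^2_{p0} = \Rel_p$, and by Lemma \ref{lemma:trivialaction} it has $E^2_{pq} = \Rel_p \otimes \HH_q(Y_{n+1})$ for $q \leq n-r+1$.

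In case (a), both $f$ and $g$ are therefore $c$-connected. In case (b), the map $gf$ is $c$-connected and $f$ is $(c-1)$-connected, so $g$ is $c$-connected. As in Lemma \ref{lemma:absolute}, a first nonzero $\Rel_p$ with $p \leq c$ would survive to $E^{\infty}$. So there is none.
\end{proof}

\section{Background II: nilpotent Lie algebras}
\label{section:lie}

This section gives a version with coefficients of the Lie algebra model of \cite{Goodwillie, SuslinWodzicki}. Fix a ring $R$ and $n \geq 3$, and set $A = R \otimes \Q$. Write $E_{ij}$ for the matrix units. Root-unipotence for $\St_n(R)$-modules is defined using the $x_{ij}(a)$.

\subsection{A single triangular group}

For a $\St_n(R)$-module $W$, let $W_{\sigma}$ be its $T^{\sigma}(R)$-coinvariants. For a Lie algebra, $\CC_{\bullet}$ denotes the Chevalley--Eilenberg complex.

\begin{lemma}
\label{lemma:nomizu}
Let $V$ be a root-unipotent $\St_n(R)$-module, and let $W$ be a finite-dimensional representation of $\St_n(R)$ with finite image. For each $\sigma$, the Lie algebra $\ft^{\sigma}(A)$ acts on $V$, with $(a \otimes 1)E_{ij}$ acting as $\log x_{ij}(a)$. There is a quasi-isomorphism
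\[\CC_{\bullet}(T^{\sigma}(R);V \otimes W) \rightarrow \CC_{\bullet}(\ft^{\sigma}(A);V) \otimes W_{\sigma}.\]
It is compatible with enlarging $\sigma$ and $n$, with maps of coefficients, and with conjugation by diagonal matrices.
\end{lemma}
\begin{proof}
The nilpotent nonunital ring $\ft^{\sigma}(R)$ is the directed union of its subrings $J = \bigoplus J_{ij}E_{ij}$ in which each $J_{ij}$ is a finitely generated abelian group. Fix such a $J$, large enough that $T = 1+J$ and $T^{\sigma}(R)$ have the same image in $\GL(W)$. We will treat $T$ and $J_{\Q} = J \otimes \Q$. Our formulas will not depend on $J$, so the lemma follows by taking the union.

\begin{stepsa}
We construct the action.
\end{stepsa}

As a set, $T$ is a product of finitely many cyclic groups generated by elementary matrices. So $V$ is a union of finite-dimensional $T$-submodules, and we may replace $V$ by one of them. The unipotent elements of a nilpotent linear group form a subgroup. Hence $T$ acts unipotently, and $V$ has a filtration with trivial quotients.

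The map from $T$ to the nilpotent Lie group $1+J_{\R}$ has finite kernel, and its image is a lattice. The kernel acts trivially on $V$, since it acts by unipotent operators of finite order. By Malcev's theory \cite[Chapter II]{Raghunathan}, the action extends uniquely to an algebraic action of $1+J_{\Q}$. Its derivative is the required action of $J_{\Q}$.

\begin{stepsa}
We construct the chain map.
\end{stepsa}

Given $g_0,\ldots,g_p \in T$, let $s = g_0+\sum_{i=1}^p t_i(g_i-g_0)$ be the affine simplex that they span in $1+J_{\R}$. On homogeneous chains, define
\[\nu((g_0,\ldots,g_p) \otimes v) = \int_{\Delta^p} \Bigl(s^{-1}\frac{\partial s}{\partial t_1} \wedge \cdots \wedge s^{-1}\frac{\partial s}{\partial t_p}\Bigr) \otimes s^{-1}v \; dt_1 \cdots dt_p.\]
The integrand is a polynomial with rational coefficients, so the integral lies in $\wedge^p J_{\Q} \otimes V$. It is unchanged if the $g_i$ and $v$ are all translated by one element of $T$.

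A linear functional $\varphi$ on $\wedge^p J_{\Q} \otimes V$ and a vector $v \in V$ determine a $p$-form $\varphi_v$ on $1+J_{\R}$. Its value at $g$ is given by
\[\varphi_v(g\xi_1,\ldots,g\xi_p) = \varphi(\xi_1 \wedge \cdots \wedge \xi_p \otimes g^{-1}v).\]
The Chevalley--Eilenberg differential $\partial$ is characterized by $d(\varphi_v) = (\varphi \circ \partial)_v$. Applying $\varphi$ to the integral above gives $\int_s \varphi_v$. Stokes' theorem thus shows that $\nu$ is a chain map. The map in the lemma is $\nu$ tensored with the projection $W \rightarrow W_{\sigma}$. The stated compatibilities can be read off from the formula.

\begin{stepsa}
This map is a quasi-isomorphism.
\end{stepsa}

Both complexes are exact functors of $V$, so we may assume that $V = \Q$. Suppose first that $W = \Q$. Nomizu's theorem \cite{Nomizu} says that the invariant forms on a simply connected nilpotent Lie group compute the real cohomology of any lattice in it. The dual of $\nu$ is integration of these forms, and the finite kernel does not affect rational homology. So $\nu$ is a quasi-isomorphism.

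For general $W$, let $T_0$ be the kernel of $T \rightarrow \GL(W)$. It also maps to a lattice, so $\HH_{\ast}(T_0) \cong \HH_{\ast}(T)$ by Nomizu's theorem. In particular, $T$ acts trivially on $\HH_{\ast}(T_0)$. We conclude that
\[\HH_{\ast}(T;W) = (\HH_{\ast}(T_0) \otimes W)_{T/T_0} = \HH_{\ast}(T) \otimes W_{\sigma}.\qedhere\]
\end{proof}

\subsection{The Lie algebra model}
\label{section:cech}

Let $\cF$ be a functor from the partial orders on $\{1,\ldots,n\}$, ordered by inclusion, to nonnegatively graded chain complexes. Its \v{C}ech complex $\check{\CC}(\cF)$ is the total complex of
\[p \longmapsto \bigoplus_{(\sigma_0,\ldots,\sigma_p)} \cF(\sigma_0 \cap \cdots \cap \sigma_p).\]
This construction preserves quasi-isomorphisms. Suppose that the $\cF(\sigma)$ are subcomplexes of one complex, that each is spanned by a subset of a fixed basis, and that $\cF$ preserves intersections. Then $\check{\CC}(\cF) \rightarrow \sum_{\sigma} \cF(\sigma)$ is a quasi-isomorphism, since each basis vector contributes the chains on a simplex.

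Define
\[L_n(A;V,W) = \check{\CC}\bigl(\sigma \mapsto \CC_{\bullet}(\ft^{\sigma}(A);V) \otimes W_{\sigma}\bigr).\]
Applying the above to the bar complexes of the $T^{\sigma}(R)$ and using Lemma \ref{lemma:nomizu}, we obtain a zigzag of quasi-isomorphisms
\begin{equation}
\label{eqn:liemodel}
\CC_{\bullet}(X_n(R);V \otimes W) \simeq L_n(R \otimes \Q;V,W).
\end{equation}
It has the compatibilities listed in that lemma. The definition of $L_n(A;V,W)$ makes sense for any $\Q$-algebra $A$, any compatible actions of the $\ft^{\sigma}(A)$ on $V$, and any functor $\sigma \mapsto W_{\sigma}$. It requires no relation between $A$ and $W$.

\section{Degeneration to a local ring}
\label{section:degeneration}

Keep $R$, $n \geq 3$, and $A = R \otimes \Q$. Define
\[B = \Q \oplus A\epsilon, \quad \text{where } (A\epsilon)^2 = 0.\]
This is a commutative local ring, and it depends on $A$ only as a vector space.

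Let $V$ be a root-unipotent $\St_n(R)$-module. By Lemma \ref{lemma:nomizu} and the unit map $\Q \rightarrow A$, the groups $T^{\sigma}(\Q)$ act compatibly on $V$. We thus get a root-unipotent $\St_n(\Q)$-module $V^{\flat}$, in which $x_{ij}(c)$ acts as $\exp(c \log x_{ij}(1))$. We pull it back along ring maps to $\Q$ without changing the notation.

\begin{theorem}[Degeneration]
\label{theorem:degeneration}
With this notation, the following hold.
\begin{enumerate}
\item Let $F$ be a finite quotient ring of $R$, and let $W$ be a finite-dimensional representation of $\St_n(F)$ with finite image. If $\HH_k(X_n(B \times F);V^{\flat} \otimes W) = 0$, then $\HH_k(X_n(R);V \otimes W)=0$.
\item Let $V \rightarrow V_1$ be an equivariant map to a root-unipotent $\St_{n+1}(R)$-module. If
\[\CC_{\bullet}(X_n(B);V^{\flat}) \rightarrow \CC_{\bullet}(X_{n+1}(B);V_1^{\flat})\]
is $c$-connected, then so is $\CC_{\bullet}(X_n(R);V) \rightarrow \CC_{\bullet}(X_{n+1}(R);V_1)$.
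\end{enumerate}
\end{theorem}
\begin{proof}
Let $A^+$ be the product ring $\Q \times A$, and let $\ft^{\sigma}(A^+)$ act on $V$ through the projection to $A$. The inclusion of the ideal $A = 0 \times A$ splits this projection. So $L_n(A;V,W)$ is a retract of $L_n(A^+;V,W)$.

Now decompose $A^+$ as $\Q \cdot 1 \oplus A$, where $1=(1,1)$. This gives
\[\ft^{\sigma}(A^+) = \ft^{\sigma}(\Q) \oplus \ft^{\sigma}(A),\]
where the first summand is a subalgebra and the second is an ideal. Filter $\wedge^{\bullet}\ft^{\sigma}(A^+) \otimes V$ by the number of exterior factors from $\ft^{\sigma}(A)$. The terms of the differential are of two kinds:
\begin{itemize}
\item Brackets involving a factor from $\ft^{\sigma}(\Q)$, and the action of such a factor on $V$. These preserve the number of factors from $\ft^{\sigma}(A)$.
\item Brackets of two factors from $\ft^{\sigma}(A)$, and the action of such a factor on $V$. These lower that number by one.
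\end{itemize}
The terms of the first kind make up exactly the differential of $\CC_{\bullet}(\ft^{\sigma}(B);V^{\flat})$. The filtration is natural in $\sigma$ and finite in each degree. Hence $L_n(A^+;V,W)$ has a filtration, finite in each degree, whose associated graded complex is $L_n(B;V^{\flat},W)$.

We have $(B \times F) \otimes \Q = B$. Also, $T^{\sigma}(R)$ and $T^{\sigma}(B \times F)$ both surject onto $T^{\sigma}(F)$, so they give the same $W_{\sigma}$. By \eqref{eqn:liemodel} for the ring $B \times F$, the complex $L_n(B;V^{\flat},W)$ therefore computes $\HH_{\ast}(X_n(B \times F);V^{\flat} \otimes W)$. Vanishing of $\HH_k$ passes from the associated graded complex to the filtered complex, and then to its retract. Applying \eqref{eqn:liemodel} for $R$ proves (a).

For (b), take $W = \Q$ and omit $F$. The retraction, the filtration, and \eqref{eqn:liemodel} all commute with stabilization, so the same argument applies to the mapping cones.
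\end{proof}

\section{Finite-index subgroups of elementary groups}
\label{section:el}

We need one standard fact about Steinberg groups.

\begin{lemma}
\label{lemma:steinberg}
Let $B$ be a ring, let $F$ be a finite ring, and let $n \geq 3$. Then $\St_n(B \times F) = \St_n(B) \times \St_n(F)$, and $\St_n(F)$ is finite.
\end{lemma}
\begin{proof}
For the product decomposition, we must check that $x_{ij}(b,0)$ commutes with $x_{kl}(0,f)$. This is immediate from the relations unless $(k,l) = (j,i)$. In that case, write $x_{ji}(0,f) = [x_{jh}(0,f),x_{hi}(0,1)]$ for a third index $h$.

The ring $F$ has stable rank $1$. By Theorem \ref{theorem:suslin}, the kernel $\KK_{2,n}(F)$ of $\St_n(F) \rightarrow \EL_n(F)$ injects into $\KK_2(F)$, which is central in the stable Steinberg group \cite{Milnor}. Thus $\KK_{2,n}(F)$ is a central subgroup of finite index. By Schur's theorem, the commutator subgroup of $\St_n(F)$ is finite. Since $\St_n(F)$ is perfect, we are done.
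\end{proof}

\begin{proof}[Proof of Theorem \ref{maintheorem:el}]
Set $G = \EL_n(R)$, and let $W$ be the kernel of the augmentation $\Q[G/\Gamma] \rightarrow \Q$. This is a finite-dimensional representation with finite image, and $W_G = 0$. Shapiro's lemma gives
\[\HH_k(\Gamma;V) = \HH_k(G;V \otimes \Q[G/\Gamma]) = \HH_k(G;V) \oplus \HH_k(G;V \otimes W),\]
and the map in the theorem is the first projection. Our goal is thus to show that $\HH_k(G;V \otimes W) = 0$ for $k \leq n-r+1$. We may assume that $W \neq 0$.

Let $\alpha_{ij}$ be the set of $a \in R$ such that $e_{ij}(a)$ acts trivially on $W$. It is an additive subgroup of finite index. For distinct $i,j,l$, the commutator relation gives $\alpha_{ij}R \subset \alpha_{il}$ and $R\alpha_{jl} \subset \alpha_{il}$. So all the $\alpha_{ij}$ are equal to one two-sided ideal $\alpha$, and $W$ is a representation of $\St_n(F)$ for the finite ring $F = R/\alpha$.

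Let $B$ be as in \S \ref{section:degeneration}. The finite group $\St_n(F)$ has no coinvariants in $W$, so $\HH_{\ast}(\St_n(F);W)=0$. By Lemma \ref{lemma:steinberg} and the K\"{u}nneth formula,
\[\HH_k(\St_n(B \times F);V^{\flat} \otimes W) = 0 \quad \text{for all $k$}.\]
The ring $B \times F$ is semilocal, so it satisfies $(\SR_2)$. Lemma \ref{lemma:absolute}(a) gives
\[\HH_k(X_n(B \times F);V^{\flat} \otimes W) = 0 \quad \text{for $k \leq n-2$}.\]
By Theorem \ref{theorem:degeneration}(a), we have $\HH_k(X_n(R);V \otimes W)=0$ for $k \leq n-2$. Since $n-r+1 \leq n-2$, Lemma \ref{lemma:absolute}(b) now shows that $\HH_k(G;V \otimes W)=0$ for $k \leq n-r+1$.
\end{proof}

\section{A vanishing theorem over the rational numbers}
\label{section:vanishing}

The following statements about $\SL_n(\Q)$ are known by other methods; see \cite{BorelYang, Schlichting}. We prove them with Volodin spaces so that our argument does not depend on automorphic forms.

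\begin{theorem}
\label{theorem:vanishing}
Let $n \geq 3$.
\begin{enumerate}
\item If $V$ is a nontrivial irreducible algebraic representation of $\SL_n$, then $\HH_k(X_n(\Q);V)$ and $\HH_k(\SL_n(\Q);V)$ vanish for $k \leq n-2$.
\item The map $\CC_{\bullet}(\SL_n(\Q)) \rightarrow \CC_{\bullet}(\SL_{n+1}(\Q))$ is $(n-1)$-connected.
\end{enumerate}
\end{theorem}
\begin{proof}
Let $V$ be irreducible with highest weight $\lambda$, possibly zero. By \S \ref{section:cech}, the homology $\HH_{\ast}(X_n(\Q);V)$ is computed by
\[C(V) = \sum_{\sigma} \wedge^{\bullet}\ft^{\sigma}(\Q) \otimes V \subset \CC_{\bullet}(\fsl_n;V).\]
This is equivariant for the diagonal subgroup $\cD \subset \SL_n(\Q)$, which acts by conjugation on $X_n(\Q)$ and in the given way on $V$. The complex $C(V)$ is the direct sum of its weight spaces.

\begin{stepsb}
For $k \leq n-2$, the group $\HH_k(C(V))$ has weight zero.
\end{stepsb}

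Let $t \in \cD$ and $q \leq n-2$. Theorem \ref{theorem:suslin} gives $\HH_q(Y_n(\Q)) \cong \HH_q(Y_{2n}(\Q))$. The monomial matrices in $\GL_{2n}(\Q)$ act on $Y_{2n}(\Q)$ by conjugation. The matrix $\diag(1_n,t)$ fixes $Y_n(\Q)$ pointwise, so it acts trivially on $\HH_q(Y_{2n}(\Q))$. Hence so does its conjugate $\diag(t,1_n)$. Thus conjugation by $t$ is trivial on $\HH_q(Y_n(\Q))$. By Lemma \ref{lemma:trivialaction}, so is right translation by $t^{-1}$.

On $\CC_{\bullet}(X_n(\Q);V) = (\CC_{\bullet}(Y_n(\Q)) \otimes V)_{\SL_n(\Q)}$, the element $t$ acts by
\[y \otimes v \longmapsto tyt^{-1} \otimes tv = yt^{-1} \otimes v.\]
It therefore acts trivially on the rows $q \leq n-2$ of \eqref{eqn:coverss}, and so unipotently on $\HH_k(C(V))$ for $k \leq n-2$. This rules out nonzero weights.

\begin{stepsb}
Conclusion (b) holds.
\end{stepsb}

A nonempty sum of roots belonging to one partial order is nonzero. So the weight zero part of $C(\Q)$ is $\Q$, in degree $0$. By Step 1, the reduced homology of $X_n(\Q)$ vanishes up to degree $n-2$, and that of $X_{n+1}(\Q)$ vanishes up to degree $n-1$. Now apply Lemma \ref{lemma:relative}(b) with $r=2$ and $c=n-1$.

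\begin{stepsb}
We resolve $C(V)$ using nilradicals of parabolic subalgebras.
\end{stepsb}

This is modeled on Wagoner's description of Volodin's construction \cite{Wagoner}. For an ordered partition $\pi$ of $\{1,\ldots,n\}$, let $\sigma_{\pi}$ be the set of $(i,j)$ such that $i$ lies in an earlier block than $j$. Ordered partitions index the faces $\Pi_{\pi}$ of the permutohedron. A partition with $b$ blocks gives a face of dimension $n-b$, and $\Pi_{\pi'} \subset \Pi_{\pi}$ exactly when $\sigma_{\pi} \subset \sigma_{\pi'}$. The cellular boundary thus gives a double complex
\[\bigoplus_{\dim \Pi_{\pi} = p} \wedge^q \ft^{\sigma_{\pi}}(\Q) \otimes V\]
with an augmentation to $C(V)$.

We claim that the augmentation is a quasi-isomorphism. The exterior monomials in the $E_{ij}$ that occur in $C(V)$ correspond to sets $S$ of pairs that are contained in some partial order. In the $p$-direction, such a monomial contributes the cellular chains, with coefficients in $V$, of
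\[\Pi(S) = \bigcup_{S \subset \sigma_{\pi}} \Pi_{\pi}.\]
It is enough to see that $\Pi(S)$ is contractible. Let $O(S)$ be the set of $x \in \R^n$ with $x_i<x_j$ for all $(i,j) \in S$. This is nonempty and convex, and it is covered by the open convex sets $O(\sigma_{\pi})$ with $S \subset \sigma_{\pi}$. A family of the $O(\sigma_{\pi})$ has a common point exactly when the $\sigma_{\pi}$ lie in a common total order. The same is true of the faces $\Pi_{\pi}$. The nerve lemma gives $\Pi(S) \simeq O(S)$, proving the claim.

We obtain a $\cD$-equivariant spectral sequence
\begin{equation}
\label{eqn:permutohedron}
E^1_{pq} = \bigoplus_{\text{$\pi$ with $n-p$ blocks}} \HH_q(\ft^{\sigma_{\pi}}(\Q);V) \Longrightarrow \HH_{p+q}(C(V)).
\end{equation}

\begin{stepsb}
Conclusion (a) holds.
\end{stepsb}

Assume that $\lambda \neq 0$, and let $\pi$ have $b$ blocks. After permuting coordinates, $\ft^{\sigma_{\pi}}(\Q)$ consists of the strictly block lower triangular matrices. By Kostant's theorem \cite{Kostant}, $\HH_q(\ft^{\sigma_{\pi}}(\Q);V)$ is a sum of irreducible representations of the block diagonal subalgebra. Their highest weights have the form $w(\lambda+\rho)-\rho$, where $w \in \fS_n$ has length $q$ and $\rho$ is half the sum of the positive roots.

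Suppose that one of these contains the weight zero. The center of the block diagonal subalgebra then acts trivially on it. So for each of the $b-1$ indices $i<n$ at which a block ends, the fundamental coweight $\omega_i^{\vee}$ satisfies
\[\langle w(\lambda+\rho)-\rho,\omega_i^{\vee} \rangle = 0.\]
If the simple reflection $s_i$ were absent from a reduced word for $w$, then $w$ would fix $\omega_i^{\vee}$, and we would get $\langle \lambda,\omega_i^{\vee}\rangle = 0$. This is impossible, since $\lambda$ is dominant and nonzero and the inverse Cartan matrix has positive entries. So all $b-1$ of these reflections occur, and $q \geq b-1$.

The weight zero part of \eqref{eqn:permutohedron} therefore lies in total degree at least $(n-b)+(b-1) = n-1$. Together with Step 1, this shows that $\HH_k(X_n(\Q);V)=0$ for $k \leq n-2$. Lemma \ref{lemma:absolute}(b) gives the same for $\SL_n(\Q)$.
\end{proof}

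\begin{remark}
By \eqref{eqn:liemodel}, the spaces $X_n(\Z)$ and $X_n(\Q)$ have the same homology with coefficients in $V$. So Lemma \ref{lemma:absolute}(b) and Theorem \ref{maintheorem:el} give $\HH_k(\Gamma;V)=0$ for $k \leq n-2$, for all finite-index $\Gamma < \SL_n(\Z)$ and all nontrivial irreducible $V$. This recovers Borel's vanishing theorem in the range of \cite{LiSun}.
\end{remark}

\section{Unipotence and coinvariants}
\label{section:unipotence}

In this section, $R$ is a nonzero ring of finite stable rank and $M$ is a $\VIC(R)$-module over $\Q$ that is polynomial of degree $d \geq -1$ starting at $m \geq 0$. We will often use that the image of $M_n$ in $M_{n+l}$ is fixed by the copy of $\GL_l(R)$ in the last $l$ coordinates.

\subsection{Unipotence}

For finite-dimensional coefficients and large $n$, unipotence of elementary matrices is derived in \cite{Putman} from a theorem of Harman \cite{Harman}. See \cite{DjamentVespa} for related structure theory. The following direct argument needs no finiteness.

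\begin{lemma}
\label{lemma:unipotent}
For $n \geq m$, each elementary matrix $e \in \GL_n(R)$ satisfies $(e-1)^{2^{d+1}-1} = 0$ on $M_n$.
\end{lemma}
\begin{proof}
We induct on $d$. For $d=-1$ we have $M_n=0$. Let $d \geq 0$, set $b = 2^d-1$, and assume without loss of generality that $e = e_{12}(a)$. The successive quotients of $M_n \subset M_{n+1} \subset M_{n+2}$ are $(DM)_n$ and $(DM)_{n+1}$, and both are killed by $(e-1)^b$. Hence
\[I = (e-1)^{2b}M_{n+2} \subset M_n.\]
The centralizer of $e$ in $\GL_{n+2}(R)$ preserves $I$. It contains the three matrices on the right side of
\[e = \bigl[[e_{1,n+1}(a),e_{n+1,n+2}(1)],e_{n+2,2}(1)\bigr].\]
The matrix $e_{n+1,n+2}(1)$ fixes $M_n$, so it acts trivially on $I$. Therefore so does $e$, and $(e-1)^{2b+1}$ kills $M_{n+2} \supset M_n$.
\end{proof}

\begin{lemma}
\label{lemma:algebraic}
For $n \geq \max(m,3)$, the $\St_n(\Q)$-module $M_n^{\flat}$ comes from an algebraic representation of $\SL_n$.
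\end{lemma}
\begin{proof}
By Lemma \ref{lemma:nomizu}, the operators $\xi_{ij} = \log e_{ij}(1)$ satisfy $[\xi_{ij},\xi_{jl}] = \xi_{il}$ for $i \neq l$, and $[\xi_{ij},\xi_{kl}]=0$ for $j \neq k$ and $i \neq l$. These relations present $\fsl_n$. Indeed, set $h_{ij} = [\xi_{ij},\xi_{ji}]$. The Jacobi identity gives $h_{ij}+h_{jl} = h_{il}$, and then $[h_{ij},\xi_{kl}] \in \Q\xi_{kl}$. So the Lie algebra that they present has dimension at most $n^2-1$.

The annihilator of $M_n$ in $U(\fsl_n)$ is a two-sided ideal, so it is invariant under conjugation by $\SL_n(\Q)$. By Lemma \ref{lemma:unipotent} it contains a power of $E_{12}$, and the conjugates of $E_{12}$ span $\fsl_n$. By the Poincar\'{e}--Birkhoff--Witt theorem, it has finite codimension. Thus $M_n$ is a sum of finite-dimensional $\fsl_n$-modules. These integrate to $\SL_n$, with $e_{ij}(c)$ acting as $\exp(c\xi_{ij})$.
\end{proof}

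This structure is defined by the $e_{ij}(1)$, so it is compatible with stabilization and with maps of $\VIC(R)$-modules.

\subsection{Stability of coinvariants}

Taking $\SL_n$-coinvariants is exact on algebraic representations. We will use this repeatedly.

\begin{proposition}
\label{proposition:coinvariants}
Let $q \geq 0$ and $n \geq \max(m,3)$. The map
\[\bigl(\fsl_n^{\otimes q} \otimes M_n^{\flat}\bigr)_{\SL_n} \rightarrow \bigl(\fsl_{n+1}^{\otimes q} \otimes M_{n+1}^{\flat}\bigr)_{\SL_{n+1}}\]
is surjective for $n \geq d+q$ and bijective for $n \geq d+q+1$.
\end{proposition}
\begin{proof}
We make two reductions and then count weights.

\begin{stepsc}
We may replace $\fsl$ by $\fgl$ and assume that $m=0$.
\end{stepsc}

For $q \geq 1$, the module $\fsl_n^{\otimes q}$ is the kernel of the map $\fgl_n^{\otimes q} \rightarrow (\fgl_n^{\otimes (q-1)})^{\oplus q}$ given by the $q$ traces. This map commutes with stabilization. Suppose that the proposition holds for $\fgl$. Tensor with $M_n^{\flat}$ and take coinvariants. For $n \geq d+q$, stabilization is then surjective on the source and injective on the target, so it is surjective on the kernel. For $n \geq d+q+1$ it is injective on the source, and hence on the kernel.

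For $\fgl$, we lower $m$ by the shifting device of \cite{Putman}. There is nothing to prove if $d=-1$. If $d \geq 0$ and $m \geq 1$, then
\[0 \longrightarrow M \longrightarrow \Sigma M \longrightarrow DM \longrightarrow 0\]
is exact in ranks at least $m$. The modules $\Sigma M$ and $DM$ are polynomial of degrees $d$ and $d-1$, starting at $m-1$. The argument of the previous paragraph deduces the result for $M$ from the result for these two. By induction, we may assume that $m=0$.

From now on, for a finite set $S$ of positive integers we regard $M_S = M(R^S)$ as a subspace of $\bigcup_n M_n$.

\begin{stepsc}
The $M_n$ are algebraic representations of $\GL_n$, and stabilization preserves weights.
\end{stepsc}

For $x \in M_S$ and $i \geq 1$, define $h_i x = (E_{ii}-E_{jj})x$ for any $j \notin S \cup \{i\}$. Traceless matrices supported outside $S$ kill $x$. So this does not depend on $j$, and $h_ix=0$ for $i \notin S$. For $i \in S$, using two different indices $j$ and $j'$ shows that
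\[h_i x \in M_{S \cup \{j\}} \cap M_{S \cup \{j'\}} = M_S.\]
The last equality is the injectivity of $(DM)_S \rightarrow (DM)_{S \cup \{j'\}}$.

Thus each $M_S$ is a sum of joint eigenspaces of the $h_i$, with weights supported on $S$. Moreover, $M_n$ is invariant under the algebraic action of $\GL_n$ on $M_{n+1}^{\flat}$ given by $g \mapsto \diag(g,\det(g)^{-1})$. In this action $E_{ii}$ acts as $h_i$. These actions are compatible as $n$ varies.

A permutation $\tau \in \fS_n$ now acts on $M_n$ in two ways: through the $\VIC(R)$-structure and through the algebraic group $\GL_n$. They agree. Indeed, the two actions of $\SL_{n+2}(\Z)$ on $M_{n+2}$ agree on elementary matrices. One of $\tau$ and $\tau \cdot (n+1,n+2)$ lies in that group, and the transposition $(n+1,n+2)$ fixes $M_n$ in both actions.

\begin{stepsc}
For each finite set $U$, let $P_U$ be any complement to $\sum_{U' \subsetneq U} M_{U'}$ in $M_U$. Then $M_S = \bigoplus_{U \subset S} P_U$, and $P_U = 0$ for $|U|>d$.
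\end{stepsc}

We prove the decomposition by induction on $|S|$, for all polynomial $M$ starting at $0$ at once. It is clear for $S = \emptyset$. Write $S = S' \sqcup \{j\}$, so that $M_S/M_{S'} = (DM)_{S'}$. For $U \subset S'$, the space $P_{U \cup \{j\}}$ maps isomorphically to a complement to $\sum_{U' \subsetneq U}(DM)_{U'}$ in $(DM)_U$. The decomposition of $M_S$ thus follows from those of $M_{S'}$ and $(DM)_{S'}$. The same isomorphism gives the vanishing by induction on $d$.

By averaging a weight-preserving projection over the permutations of $U$, we can choose the $P_U$ to be sums of weight spaces and to be compatible with all bijections. Fix such a choice. In the language of \cite{ChurchEllenbergFarb}, we have written $M$ as a sum of induced FI-modules.

\begin{stepsc}
We count weights.
\end{stepsc}

Set $N_n = \fgl_n^{\otimes q} \otimes M_n$. It is the direct sum of the spaces
\[E_{i_1j_1} \otimes \cdots \otimes E_{i_qj_q} \otimes P_U.\]
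Define the {\em support} of such a summand to be $U \cup \{i_1,j_1,\ldots,i_q,j_q\}$. At an index $i \notin U$, the weight of a vector in this summand is the number of times that $i$ occurs among the $i_l$ minus the number of times that it occurs among the $j_l$. In particular, it is $\pm 1$ if $i$ occurs just once. Since $|U| \leq d$ for nonzero summands, we obtain the following:
\begin{enumerate}[(i)]
\item A summand containing the weight zero has support of size at most $d+q$.
\item A summand containing a root as a weight has support of size at most $d+q+1$.
\item If a weight $(c,\ldots,c)$ with $c \neq 0$ occurs, then $n \leq d+q$. Indeed, either every index outside $U$ is among the $i_l$, or every such index is among the $j_l$.
\end{enumerate}

Let $N_n^0$ be the weight zero space, and let $N_n^1$ be the sum of the weight spaces of the roots. Then $(N_n)_{\GL_n}$ is the cokernel of the map $N_n^1 \rightarrow N_n^0$ that applies $E_{ij}$ to vectors whose weight is opposite to that of $E_{ij}$. Since $\fS_n$ acts trivially on this cokernel, we have an exact sequence
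\[(N_n^1)_{\fS_n} \longrightarrow (N_n^0)_{\fS_n} \longrightarrow (N_n)_{\GL_n} \longrightarrow 0.\]
It is compatible with stabilization.

For $a \in \{0,1\}$, let $N^a[s]$ be the part of $N_n^a$ with support exactly $\{1,\ldots,s\}$. It does not depend on $n \geq s$, and
\[(N_n^a)_{\fS_n} = \bigoplus_{s \leq n} (N^a[s])_{\fS_s}.\]
By (i) and (ii), this is independent of $n$ for $n \geq d+q+a$. So $(N_n)_{\GL_n} \rightarrow (N_{n+1})_{\GL_{n+1}}$ is surjective for $n \geq d+q$ and bijective for $n \geq d+q+1$.

Finally, $(N_n)_{\SL_n}$ is a sum of powers of the determinant. It always surjects onto $(N_n)_{\GL_n}$, and by (iii) the two are equal for $n \geq d+q+1$. The proposition follows.
\end{proof}

\section{Stability for general linear groups}
\label{section:gl}

We will use Vaserstein's theorem \cite{Vaserstein} that if $R$ satisfies $(\SR_r)$ and $n \geq r$, then $\GL_n(R) \rightarrow \KK_1(R)$ is surjective with kernel $\EL_n(R)$. It gives an extension
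\begin{equation}
\label{eqn:vaserstein}
1 \longrightarrow \EL_n(R) \longrightarrow \GL_n^{\cK}(R) \longrightarrow \cK \longrightarrow 1.
\end{equation}

\begin{proof}[Proof of Theorem \ref{maintheorem:gl}]
We may assume that $R \neq 0$. Fix $c \geq 0$ and
\[n \geq \max(m,r,c+d,c+r-2).\]
We will show that stabilization is $c$-connected. The theorem is then the cases $c=k$ and $c=k+1$. Since $r \geq 3$, we have $c \leq n-1$. Let $A$ and $B$ be as in \S \ref{section:degeneration}.

\begin{stepsd}
The map $\CC_{\bullet}(\EL_n(B);M_n^{\flat}) \rightarrow \CC_{\bullet}(\EL_{n+1}(B);M_{n+1}^{\flat})$ is $c$-connected.
\end{stepsd}

Since $B$ is commutative and local,
\[\EL_n(B) = \SL_n(B) = (\fsl_n \otimes A) \rtimes \SL_n(\Q).\]
The normal subgroup is a $\Q$-vector space that acts trivially on $M_n^{\flat}$. The Hochschild--Serre spectral sequence thus has
\[E^2_{pq}(n) = \HH_p(\SL_n(\Q);V_{q,n}), \quad \text{where } V_{q,n} = \wedge^q(\fsl_n \otimes A) \otimes M_n^{\flat}.\]
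By Lemma \ref{lemma:algebraic}, the representation $V_{q,n}$ is algebraic. Projecting to its coinvariants gives a split surjection
\[E^2_{pq}(n) \rightarrow \HH_p(\SL_n(\Q)) \otimes (V_{q,n})_{\SL_n}\]
that commutes with stabilization. By Theorem \ref{theorem:vanishing}(a), it is bijective for $p \leq n-2$, and its analogue for $n+1$ is bijective for $p \leq n-1$. Also, $V_{q,n}$ is a direct summand of $A^{\otimes q} \otimes \fsl_n^{\otimes q} \otimes M_n^{\flat}$, compatibly with stabilization. So the conclusion of Proposition \ref{proposition:coinvariants} holds for its coinvariants. Combining this with Theorem \ref{theorem:vanishing}(b), we find:
\begin{itemize}
\item If $p+q<c$, then $p \leq n-2$ and $n \geq d+q+1$, so $E^2_{pq}(n) \rightarrow E^2_{pq}(n+1)$ is bijective.
\item If $p+q=c$, then $p \leq n-1$ and $n \geq d+q$, so it is surjective.
\end{itemize}
The comparison theorem completes this step.

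\begin{stepsd}
The map $\CC_{\bullet}(\EL_n(R);M_n) \rightarrow \CC_{\bullet}(\EL_{n+1}(R);M_{n+1})$ is $c$-connected.
\end{stepsd}

The ring $B$ satisfies $(\SR_2)$ and $c \leq n-1$, so Lemma \ref{lemma:relative}(a) transfers Step 1 to the Volodin spaces of $B$. The modules $M_n$ and $M_{n+1}$ are root-unipotent by Lemma \ref{lemma:unipotent}, so Theorem \ref{theorem:degeneration}(b) transfers it to the Volodin spaces of $R$. Since $c \leq n-r+2$, Lemma \ref{lemma:relative}(b) transfers it to the elementary groups of $R$.

\begin{stepsd}
The same holds for $\GL_n^{\cK}(R)$.
\end{stepsd}

Stabilization induces a map between the Hochschild--Serre spectral sequences of \eqref{eqn:vaserstein} for $n$ and $n+1$. On the second page it is
\[\HH_p(\cK;\HH_q(\EL_n(R);M_n)) \rightarrow \HH_p(\cK;\HH_q(\EL_{n+1}(R);M_{n+1})).\]
By Step 2, this is bijective for $q<c$ and surjective for $(p,q)=(0,c)$. The comparison theorem finishes the proof.
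\end{proof}

\section{Stability for congruence subgroups}
\label{section:congruence}

\subsection{From elementary groups to general linear groups}

As in \cite{Putman}, the remaining issue is the action of $\KK_1(R)$.

\begin{proof}[Proof of Theorem \ref{maintheorem:congruence}]
Fix $n \geq \max(m,r,k+d+1,k+r-1)$ and let $q \leq k$. We first check that $\GL_n(R)$ acts trivially on $\HH_q(\EL_n(R);M_n)$. By Theorem \ref{maintheorem:gl} for the zero subgroup of $\KK_1(R)$, the $\GL_n(R)$-equivariant map
\[\HH_q(\EL_n(R);M_n) \rightarrow \HH_q(\EL_{2n}(R);M_{2n})\]
is an isomorphism. For $g \in \GL_n(R)$, the matrices $\diag(g,1_n)$ and $\diag(1_n,g)$ differ by an element of $\EL_{2n}(R)$, so they act in the same way on the target. The second of them centralizes $\EL_n(R)$ and fixes $M_n$, so it acts trivially.

Now let $\Gamma_0 = \Gamma \cap \EL_n(R)$, and let $\cK'$ be the image of $\Gamma$ in $\cK$. These have finite index in $\EL_n(R)$ and $\cK$. The extension of $\cK'$ by $\Gamma_0$ maps to \eqref{eqn:vaserstein}. On Hochschild--Serre spectral sequences, this gives
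\begin{equation}
\label{eqn:finalss}
\HH_p(\cK';\HH_q(\Gamma_0;M_n)) \rightarrow \HH_p(\cK;\HH_q(\EL_n(R);M_n)).
\end{equation}
For $q \leq k$, Theorem \ref{maintheorem:el} and Lemma \ref{lemma:unipotent} show that the map of coefficients is an isomorphism, and we have just seen that the coefficients are trivial modules. A finite-index subgroup of an abelian group has the same rational homology as the whole group. So \eqref{eqn:finalss} is bijective for $q \leq k$ and all $p$. By the transfer, it is surjective for $(p,q) = (0,k+1)$. The comparison theorem with $c=k+1$ gives the result.
\end{proof}

\subsection{Sharpness}

For a finite field $\Field$, the ring $\Field[t]$ satisfies $(\SR_3)$, and $\EL_n(\Field[t]) = \SL_n(\Field[t])$. The following shows that Theorems \ref{maintheorem:el} and \ref{maintheorem:congruence} do not extend to $k=n-1$. Homology in this degree is familiar from Harder's work \cite{Harder}. We include a short direct proof of what we need.

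\begin{proposition}
\label{proposition:sharp}
Fix $n \geq 3$. Let $G = \SL_n(\Field[t])$, and let $\Gamma$ be its congruence subgroup of level $t^2$. If $|\Field|$ is large enough, then $\HH_{n-1}(\Gamma) \rightarrow \HH_{n-1}(G)$ is not injective.
\end{proposition}
\begin{proof}
We work over $\Cx$. Set $\oG = G/\Gamma = \fsl_n(\Field) \rtimes \SL_n(\Field)$, and fix a nontrivial additive character $\psi$ of $\Field$. The characters of $\fsl_n(\Field)$ are $\chi_{\xi}(z) = \psi(\tr(\xi z))$, where $\xi$ is an $n \times n$ matrix modulo scalars. Let $W$ be the sum of the representations of $\oG$ induced from those $\chi_{\xi}$ for which $\xi$ has irreducible characteristic polynomial. Then $W$ is a direct summand of the augmentation ideal of $\Cx[\oG]$, and it is free over $\Cx[\SL_n(\Field)]$. Its dimension is $\theta|\oG|$, where $\theta$ is the proportion of matrices with irreducible characteristic polynomial. This proportion tends to $1/n$ as $|\Field|$ grows. By Shapiro's lemma, it suffices to show that $\HH_{n-1}(G;W) \neq 0$.

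The group $G$ acts on the Bruhat--Tits building of $\SL_n(\Field((t^{-1})))$, which is contractible of dimension $n-1$. Soul\'{e} \cite{Soule} proved that the sector $\{x_1 \geq \cdots \geq x_n\} \subset \R^n/\R$ is a strict fundamental domain. The stabilizer of a simplex with barycenter $x$ is the finite group
\[G_x = \{g \in G \mid \deg(g_{ij}) \leq x_i-x_j \text{ for all $i,j$}\}.\]
So $\HH_{\ast}(G;W)$ is computed by a complex with one summand $W_{G_x}$ for each simplex of the sector.

If $x_i-x_{i+1} \geq 1$, then $G_x$ contains $1+tz$ for all $z$ in the upper right $i \times (n-i)$ block of $\fsl_n(\Field)$. A character $\chi_{\xi}$ is trivial on this block only if $\xi$ is block triangular, so $W_{G_x}=0$. The number of remaining simplices is a constant $\kappa$ depending only on $n$.

Let $H$ be the upper triangular subgroup of $\SL_n(\Field)$. It is the stabilizer of the chamber at the tip of the sector, so the chains in degree $n-1$ have dimension at least $\theta|\oG|/|H|$. A simplex of dimension $n-2$ has $x_i-x_j \in \Z$ for some $i<j$. Its stabilizer contains $H$ and either $e_{ji}(\Field)$ or $e_{ij}(t\Field)$, so the image of the stabilizer in $\oG$ has order at least $|\Field||H|$. The chains in degree $n-2$ thus have dimension at most $\kappa|\oG|/(|\Field||H|)$. Once $\theta > \kappa/|\Field|$, the top differential has a nonzero kernel, and $\HH_{n-1}(G;W) \neq 0$.
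\end{proof}

\end{document}
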